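\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{Div}

\title{\bf The blow-up rate for perturbed semilinear wave equations at and beyond the conformal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study focusing semilinear wave equations whose nonlinearity varies regularly at infinity with a Sobolev subcritical index $p$. If $p$ is conformal or subconformal, we prove that the blow-up rate at every non-characteristic point is that of the associated ODE. This covers every perturbation $o(|U|^p)$ of the pure power and every slowly varying factor, with no symmetry assumption. In the whole superconformal range, where the results are new even for the pure power, we obtain the ODE rate at the first blow-up time, at almost every non-characteristic point, and at every non-characteristic point satisfying an explicit slope condition. At the remaining non-characteristic points we improve the known bound by a power. The proof uses a multiplier supported in a space-like cone and the flux through null hyperplanes.
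\end{abstract}

\section{Introduction}

We are concerned with the rate of blow-up for real solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\partial_t^2U=\Delta U+h(U)+g(x,t,\partial U),\\[2pt]
(U,\partial_tU)(0)\in H^1_{loc,u}(\R^N)\times L^2_{loc,u}(\R^N),
\end{array}\right.
\end{equation}
where $N\ge2$, $\partial U=(\partial_tU,\nabla U)$, and the uniformly local norms are suprema over unit balls. The conformal and Sobolev exponents are
\[
p_c=1+\frac4{N-1},\qquad p_S=1+\frac4{N-2}\quad(p_S=\infty\text{ if }N=2).
\]
Throughout, $1<p<p_S$, and $h$, $g$ are continuous functions such that
\begin{align*}
(H_h)\qquad& h>0\text{ near }+\infty\quad\text{and}\quad \lim_{A\to+\infty}\frac{h(Av)}{h(A)}=|v|^{p-1}v\quad\text{for all }v\ne0,\\
(H_g)\qquad& |g(x,t,\xi)|\le M(1+|\xi|)\quad\text{for all }x,\ t,\ \xi.
\end{align*}
The main examples are
\begin{align}
h(v)&=|v|^{p-1}v+f(v),\qquad f(v)=o(|v|^p)\ \text{ as }|v|\to\infty,\label{ex1}\\
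h(v)&=|v|^{p-1}v\,\log^a(2+v^2),\qquad a\in\R.\label{ex2}
\end{align}
We write $H(v)=\int_0^vh$ and $e(U)=|\partial U|^2+|H(U)|$.

\medskip

A blow-up solution is defined on a maximal influence domain $D_U=\{0<t<T(x)\}$, where $T$ is $1$-Lipschitz (see Alinhac \cite{Al}). The graph of $T$ is the blow-up graph. A point $x_0$ is \emph{non-characteristic, with slope} $\delta_0\in(0,1)$, if
\begin{equation}\label{nc}
T(x)\ge T(x_0)-\delta_0|x-x_0|\qquad\text{for $x$ near }x_0.
\end{equation}
By a \emph{solution} we mean a distributional solution in $D_U$ with the following three properties, which are all that we need from the Cauchy theory in $H^1\times L^2$.
\begin{enumerate}[(S1)]
\item On every compact cylinder in $D_U$, the pair $(U,\partial_tU)$ is continuous in time with values in $H^1\times L^2$.
\item The local balance laws \eqref{em} for energy and momentum hold. Appendix A recalls why this is so for locally bounded solutions and for Strichartz solutions.
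\item The domain is maximal: if a truncated cone $\{t_1\le t<t_2,\ |x-x_1|<R-t\}$ with $t_1<t_2<R$ lies in $D_U$, and the $H^1\times L^2$ norms of $(U,\partial_tU)$ on its sections are bounded, then it still lies in $D_U$ when $t_2$ is slightly increased.
\end{enumerate}
Property (S3) is used only for the lower bounds.

\medskip

For the pure power with $p\le p_c$, Merle and Zaag proved that the blow-up rate is that of the ODE $u''=u^p$, first at the blow-up time \cite{MZ1,MZ2} and then at every non-characteristic point \cite{MZ3}. Following Antonini and Merle \cite{AM}, they used a Lyapunov functional in the similarity variables
\begin{equation}\label{sim}
y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),\qquad w_{x_0}(y,s)=(T(x_0)-t)^{\frac2{p-1}}U(x,t).
\end{equation}
Hamza and Zaag \cite{HZ1,HZ2} extended this to \eqref{ex1} with $|f(v)|\le M(1+|v|^q)$, $q<p$. Hamza and Saidi considered the stronger perturbations
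\begin{equation}\label{strong}
|f(v)|\le M\Big(1+\frac{|v|^p}{\log^a(2+v^2)}\Big).
\end{equation}
They obtained the ODE rate for $p<p_c$ and $a>1$ in \cite{HS1}. In \cite{HS2}, which is the starting point of the present paper, they obtained it for $p=p_c$, $a>2$ and radial solutions. Hamza \cite{H1} removed the radial assumption, still for $a>2$. For the nonlinearity \eqref{ex2}, the rate is known when $p<p_c$ (Hamza and Zaag \cite{HZ4}; see Roy and Zaag \cite{RZ} for a $\log\log$ factor), and when $p=p_c$ and $a<0$ (Hamza \cite{H2}). The case $p=p_c$, $a>0$ is left open in \cite{H2}.

\medskip

For $p_c<p<p_S$ the rate has remained open even for the pure power. Killip, Stovall and Vi\c san \cite{KSV} proved upper bounds, which Hamza and Zaag refined in \cite{HZ3,HZ5}. The best general estimate at a non-characteristic point is that of \cite{HZ5}:
\begin{equation}\label{best}
\int_{T(x_0)-\lambda}^{T(x_0)-\lambda/2}\!\int_{B(x_0,T(x_0)-t)}|\partial U|^2\,dx\,dt=O(|\log\lambda|^{-q})\quad\text{as }\lambda\to0,\text{ for all }q>0.
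\end{equation}
The ODE predicts $O(\lambda^\mu)$ instead, where
\[
\mu=N-1-\frac4{p-1}.
\]
Note that $\mu\le0$ means $p\le p_c$, and $\mu<1$ means $p<p_S$. Kaabi \cite{K} recently obtained the ODE bound under the hypothesis that $w_{x_0}$ is well approximated by multiples of explicit stationary profiles.

\medskip

To state our results, we define for small $\lambda>0$ the amplitude $A(\lambda)$ as the large positive root of
\begin{equation}\label{defA}
(p+1)\lambda^2H(A)=A^2 .
\end{equation}
A solution of $u''=h(u)$ that tends to $+\infty$ at time $T$ is equivalent to a constant multiple of $A(T-t)$. We have $A(\lambda)\sim\lambda^{-2/(p-1)}$ for \eqref{ex1}, and $A(\lambda)\sim C\lambda^{-2/(p-1)}|\log\lambda|^{-a/(p-1)}$ for \eqref{ex2}. We also set
\begin{equation}\label{defbeta}
v_p=\frac{\sqrt{(p-1)(p+3)}}{p+1}\in(0,1),\qquad
\beta(\delta)=\frac{\delta^{-1}-\delta}{v_p^{-1}-v_p}>0\quad(0<\delta<1).
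\end{equation}
We begin with an estimate on time averages.

\begin{thm}[Space-time bounds]\label{T1}
Let $U$ be a solution of \eqref{eq}, let $x_0$ be non-characteristic with slope $\delta_0$, and put
\[
I(\lambda)=\int_{T(x_0)-\lambda}^{T(x_0)-\lambda/2}\!\int_{B(x_0,T(x_0)-t)}e(U)\,dx\,dt .
\]
\begin{enumerate}[{\rm(i)}]
\item If $\mu<\beta(\delta_0)$, then $I(\lambda)\le K_1(N,p,\delta_0)\,\lambda^{N-1}A(\lambda)^2$ for all small $\lambda$.
\item If $\mu\ge\beta(\delta_0)$, then $I(\lambda)=O(\lambda^\nu)$ as $\lambda\to0$, for every $\nu<\beta(\delta_0)$.
\end{enumerate}
\end{thm}

In particular, when $p>p_c$, the logarithm in \eqref{best} is replaced by a positive power of $\lambda$ at every non-characteristic point. Our main result holds at each fixed time. For $t<T_0$ and $\lambda=T_0-t$, let
\[
\cN(x_0,T_0,t)=\frac{\|U(t)\|_{L^2(B(x_0,\lambda))}+\lambda\|\partial U(t)\|_{L^2(B(x_0,\lambda))}}{\lambda^{N/2}A(\lambda)} .
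\]

\begin{thm}[Optimal blow-up rate at non-characteristic points]\label{T2}
Let $U$ be a solution of \eqref{eq} and let $x_0$ be non-characteristic with slope $\delta_0$. Assume one of the following:
\begin{enumerate}[{\rm(a)}]
\item $1<p\le p_c$;
\item $p_c<p<p_S$ and $\mu<\beta(\delta_0)$;
\item $p_c<p<p_S$ and $T$ is differentiable at $x_0$.
\end{enumerate}
Then, for all $t$ close enough to $T(x_0)$,
\[
0<\eps_0(N,p)\le\cN(x_0,T(x_0),t)\le K_2(N,p,\delta_0).
\]
\end{thm}

By Rademacher's theorem, the conclusion holds at almost every non-characteristic point for every $p<p_S$. Since $\beta(v_p)=1>\mu$, the inequality in (b) holds whenever $\delta_0\le v_p$, and so at every local minimum of $T$. It also holds for any given $\delta_0$ if $p$ is close to $p_c$. For $N=3$ it holds for all $p<5$ as soon as $\delta_0\le0.94$.

For the equation of \cite{HS2}, Theorem \ref{T2} takes the following form in the variables \eqref{sim}. We write $B_R=B(0,R)$ and $B=B_1$.

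\begin{corol}\label{C3}
Let $p=p_c$ and $h(v)=|v|^{p_c-1}v+f(v)$ with $f(v)=o(|v|^{p_c})$. At every non-characteristic point $x_0$ of a solution of \eqref{eq}, and for all large $s$,
\[
0<\eps_0'(N)\le\|w_{x_0}(s)\|_{H^1(B)}+\|\partial_sw_{x_0}(s)\|_{L^2(B)}\le K_3(N,\delta_0).
\]
\end{corol}

At the first blow-up time no geometric condition is needed. Let $\bar T$ be the supremum of the times up to which $U$ is defined on all of $\R^N$ and $(U,\partial_tU)$ is bounded in $H^1_{loc,u}\times L^2_{loc,u}$. The next theorem extends \cite{MZ1,MZ2} to the whole subcritical range.

\begin{thm}[Optimal rate at the first blow-up time]\label{T4}
Let $1<p<p_S$ and let $U$ be a solution of \eqref{eq} with $0<\bar T<\infty$. There are $\eps_0'',K_4>0$, depending only on $N$ and $p$, such that for all $t$ close enough to $\bar T$,
\[
\eps_0''\le\sup_{x_0\in\R^N}\cN(x_0,\bar T,t)\le K_4,\qquad
\|U(t)\|_{L^2_{loc,u}}+(\bar T-t)\|\partial U(t)\|_{L^2_{loc,u}}\le K_4A(\bar T-t).
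\]
\end{thm}

\begin{rem}
Corollary \ref{C3} contains \eqref{strong} for every $a>0$. Its hypothesis cannot be weakened to $f=O(|v|^{p_c})$: for $f=|v|^{q-1}v-|v|^{p_c-1}v$ with $1<q<p_c$, the ODE solution violates the upper bound. Theorem \ref{T2}(a) also covers \eqref{ex2} at $p=p_c$ for all $a\in\R$. The constants $K_i$ do not depend on the solution or on the perturbation; only the time from which the estimates hold does.
\end{rem}

\begin{rem}
One case is not settled here: $p>p_c$, and $x_0$ is a non-characteristic point at which both (b) and (c) fail. Such points form a null set. We do not know whether the ODE rate holds there, and we prove only Theorem \ref{T1}(ii). Appendix B shows that multipliers of the kind used here cannot reach all slopes when $p>p_c$.
\end{rem}

\begin{rem}
The Lyapunov functionals of the works above come from the dilation field in the backward light cone, as \cite{KSV} makes explicit. They are matched to the self-similar scaling, so the errors due to a perturbation have to be integrable in $s$. We work instead in the wider cone given by \eqref{nc}, with the anisotropic field $t\partial_t+\theta x\cdot\nabla$, $\theta<1$, and we add a multiple of the solution as in Levine's method \cite{L}. The resulting bulk term controls all of $e(U)$, with a power of $T(x_0)-t$ to spare. To pass from averages to fixed times, we use the classical fact that the flux of null momentum through a null hyperplane contains no potential energy. This gives a Morrey estimate, which we exploit by the maximal function argument of Hedberg \cite{He} and Adams \cite{Ad}.
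\end{rem}

\paragraph{Layout of the paper.} In Section 2 we construct the multiplier and prove Theorem \ref{T1}. In Section 3 we prove a fixed-time estimate and a small data lemma, and deduce Theorem \ref{T2} and Corollary \ref{C3}. Theorem \ref{T4} is proved in Section 4.

\section{Proof of Theorem \ref{T1}}

\subsection{The nonlinearity and a multiplier identity}

Karamata's theorem \cite[Theorem 1.5.11]{BGT} states that $vk(v)/\int_0^vk\to p+1$ as $v\to+\infty$ if $k$ is continuous and regularly varying of index $p$. Applied to $h(v)$ and $-h(-v)$, which are equivalent at $+\infty$, it gives
\begin{equation}\label{kar}
\frac{vh(v)}{H(v)}\to p+1,\qquad \frac{H(-v)}{H(v)}\to1,\qquad\frac{H(v)}{v^2}\to+\infty\qquad(|v|\to\infty).
\end{equation}
Hence $H(v)/v^2$ is increasing for large $v$, the amplitude $A(\lambda)$ is well defined, and
\begin{equation}\label{logA}
\lambda A'(\lambda)/A(\lambda)\to-\tfrac2{p-1}\qquad(\lambda\to0).
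\end{equation}
Fix $q_1=\frac{p+3}2$ and $q_2\in(p+1,p_S+1)$, and define the rescaled potential
\[
H_\lambda(v)=\frac{\lambda^2}{A(\lambda)^2}H(A(\lambda)v)=\frac{H(A(\lambda)v)}{(p+1)H(A(\lambda))}.
\]
Integrating the first relation in \eqref{kar}, we find that for small $\lambda$
\begin{equation}\label{pot}
\frac{|v|^{q_1}}{2(p+1)}\le H_\lambda(v)\le|v|^{q_2}\ \text{ if }|v|\ge1,\qquad
H_\lambda(v)\to\frac{|v|^{p+1}}{p+1}\ \text{ uniformly on }[-1,1].
\end{equation}

Let $\Box=\partial_t^2-\Delta$ and $\partial_0=\partial_t$. For a covector $\xi=(\xi_0,\xi')$, put $Q(\xi)=|\xi'|^2-\xi_0^2$. Consider a solution of $\Box u=h(u)+G$, and let $\cL=\frac12Q(\partial u)-H(u)$. The balance laws in (S2) are
\begin{equation}\label{em}
\partial_t(\partial_tu\,\partial_iu)-\operatorname{div}(\nabla u\,\partial_iu)+\partial_i\cL=G\,\partial_iu,\qquad 0\le i\le N,
\end{equation}
in the sense of distributions. For a vector field $X=\sum_{i=0}^NX^i\partial_i$, put $\Div X=\sum_{i=0}^N\partial_iX^i$ and
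\[
\Pi[X](\xi)=\sum_{i=0}^N(\xi_0\,\partial_tX^i-\xi'\cdot\nabla X^i)\,\xi_i,\qquad
\cB[X]=\Pi[X](\partial u)+\cL\Div X .
\]
Let $X$ and a function $m$ be smooth and compactly supported. We test \eqref{em} against $X^i$, and the equation against $mu$. The latter is allowed because $u\in H^1_{loc}\cap L^{q_2}_{loc}$ and $|h(v)|\le C(1+|v|^{q_2-1})$. Adding the results gives
\begin{equation}\label{id}
\iint\Big(\cB[X]+m\big(uh(u)-Q(\partial u)\big)\Big)=\iint\Big(\tfrac12u^2\,\Box m-G\,(Xu+mu)\Big).
\end{equation}
We call $u$ \emph{admissible} in an open set if $u\in H^1_{loc}$, $H(u)\in L^1_{loc}$, and \eqref{id} holds there for all such $X,m$, with some $G$ satisfying $|G|\le M(1+|\partial u|)$. This notion is invariant under translations, time reversal and Lorentz transformations, up to a change of $M$.

Set $c_p=\frac12-\frac1{p+1}$, so that
\begin{equation}\label{cp}
c_p(N+1-\mu)=1,\qquad 4c_p(1-c_p)=v_p^2 .
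\end{equation}
We shall use the quadratic forms
\begin{align*}
\cR[X](\xi)&=\Pi[X](\xi)+c_p\,Q(\xi)\Div X,\\
\cT(Y,Z)(\xi)&=(Y\cdot\xi)(Z\cdot\xi)+c_p\,(Y^0Z^0-Y'\cdot Z')\,Q(\xi),
\end{align*}
where $Y=(Y^0,Y')$ and $Y\cdot\xi=\sum_iY^i\xi_i$. If $m=\frac{\Div X}{p+1}+n$, the integrand on the left of \eqref{id} equals
\begin{equation}\label{bulk}
\cR[X](\partial u)-nQ(\partial u)+n\,uh(u)+\Big(\frac{uh(u)}{p+1}-H(u)\Big)\Div X .
\end{equation}
For a function $\phi$, write $\phi^\sharp=\partial_t\phi\,\partial_t-\nabla\phi\cdot\nabla$. The product rule gives
\begin{equation}\label{leib}
\cR[\phi X]=\phi\cR[X]+\cT(\phi^\sharp,X),\qquad
\cB[\phi X]=\phi\cB[X]+(\phi^\sharp u)(Xu)+\cL\,X\phi .
\end{equation}

\subsection{A positive multiplier in a space-like cone}

\begin{lem}\label{L1}
Let $|\omega|=1$ and $v_1,v_2\in(-1,1)$, with $|v_1-v_2|<v_p(1-v_1v_2)$. Then the form $\cT(\partial_t+v_1\omega\cdot\nabla,\ \partial_t+v_2\omega\cdot\nabla)$ is positive definite.
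\end{lem}

\begin{proof}
The definition of $\cT$ is Lorentz invariant. A boost in the direction $\omega$ turns the two vectors into positive multiples of $\partial_t$ and $\partial_t+v\omega\cdot\nabla$, where $v=\frac{v_2-v_1}{1-v_1v_2}$. For these vectors the form is
\[
(1-c_p)\xi_0^2+v\,\xi_0\,\omega\cdot\xi'+c_p|\xi'|^2 .
\]
It is positive definite because $v^2<v_p^2=4c_p(1-c_p)$.
\end{proof}

In the rest of this section time is reversed and the vertex is at the origin. We fix $\delta\in(0,1)$, and in the cone $\{\delta|x|<t\}$ we put
\[
y=\frac xt,\qquad \varrho=\sqrt{t^2-\delta^2|x|^2},\qquad Z=t\partial_t+\theta\,x\cdot\nabla,\qquad \phi_0=t^{-b}\varrho^{\alpha}.
\]
Here $\alpha=\max(-\mu,0)$ and $b=\nu+\alpha$, so that $\phi_0$ is homogeneous of degree $-\nu$.

\begin{lem}\label{L2}
If $\mu>0$, let $0<\nu<\min(1,\beta(\delta))$. If $\mu\le0$, let $\nu-\mu$ be positive and small enough, depending on $p$ and $\delta$. Then there are $\theta\in(0,\delta^2]$, $c_1>0$ and a smooth function $\sigma(y)\ge0$ on $\{|y|<1/\delta\}$ such that
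\begin{gather}
\delta^2-\theta<v_p\,\delta(1-\theta),\label{th1}\\
\cR[\phi_0Z](\xi)\ge\phi_0\big(c_1|\xi|^2+\sigma(y)Q(\xi)\big)\qquad\text{for all }\xi.\label{pos}
\end{gather}
\end{lem}

\begin{proof}
We first choose $\theta\in(0,\delta^2]$ satisfying \eqref{th1} and
\begin{equation}\label{th2}
b\theta<v_p\,\delta(1-\theta-b).
\end{equation}
If $\mu\le0$, then $b=\nu-\mu$ is small and we take $\theta=\delta^2$. If $\mu>0$, then $b=\nu$, and the two conditions read
\[
\theta_-:=\frac{\delta(\delta-v_p)}{1-v_p\delta}<\theta<\frac{v_p\delta(1-b)}{b+v_p\delta}=:\theta_+ .
\]
We have $\theta_-<\delta^2$ and $\theta_+>0$. On clearing denominators, $\theta_-<\theta_+$ becomes $b\delta(1-v_p^2)<v_p(1-\delta^2)$, which is $b<\beta(\delta)$. So a suitable $\theta$ exists.

By \eqref{cp},
\[
\cR[Z]=\xi_0^2-\theta|\xi'|^2+c_p(1+N\theta)Q=(1-\theta)\cT(\partial_t,\partial_t)+c_p\theta\mu\,Q .
\]
Moreover $t^\sharp=\partial_t$. If $\alpha\neq0$, then $\theta=\delta^2$, so that $\varrho^\sharp=Z/\varrho$. In all cases \eqref{leib} therefore gives
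\[
\phi_0^{-1}\cR[\phi_0Z]=\cT\big(\partial_t,\ (1-\theta-b)\partial_t-b\theta\,y\cdot\nabla\big)+c_p\theta\mu\,Q+\alpha\varrho^{-2}\cT(Z,Z).
\]
By \eqref{th2} and Lemma \ref{L1}, the first term is at least $c_1|\xi|^2$, uniformly for $|y|\le1/\delta$. If $\mu>0$, this is \eqref{pos} with $\sigma=c_p\theta\mu$. If $\mu\le0$, we use $\cT(Z,Z)\ge c_p(t^2-\theta^2|x|^2)Q$ and obtain \eqref{pos} with
\[
\sigma=c_p\alpha\Big(\frac{1-\theta^2|y|^2}{1-\theta|y|^2}-\theta\Big)\ge0. \qedhere
\]
\end{proof}

\begin{prop}\label{P1}
Let $u$ be admissible in $\Omega=\{\delta|x|<t<r_0\}$, and let $\cK$ be a compact subset of $\{\delta|x|<t\}$.
\begin{enumerate}[{\rm(i)}]
\item If $\mu<\beta(\delta)$, there is $\lambda_0>0$ such that
\[
\iint_{\lambda\cK}e(u)\le C(N,p,\delta,\cK)\,\lambda^{N-1}A(\lambda)^2\qquad(0<\lambda\le\lambda_0).
\]
The number $\lambda_0$ depends on $u$ only through an upper bound for the integral of $e(u)$ over a compact subset of $\Omega$, and this subset does not depend on $u$.
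\item If $\mu\ge\beta(\delta)$, then $\iint_{\lambda\cK}e(u)=O(\lambda^\nu)$ for every $\nu\in(0,\beta(\delta))$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (i), fix $\nu\in(\mu,1)$ as in Lemma \ref{L2}; this is possible because $\mu<1$. In case (ii), the lemma applies to the given $\nu$, and $\nu<\mu<1$. Below, $c$, $c_2$ and $C$ are positive constants depending only on $N,p,\delta,\nu,\cK$. Constants $C'$ may also depend on $h$ and $M$. None depends on $\lambda$.

\medskip\noindent\emph{Step 1: the cut-off.} By \eqref{th1}, we can choose $1<R_1<R_2<1/\delta$ such that $|y|\le R_1$ on $\cK$ and
\begin{equation}\label{R1}
0\le R^{-1}-\theta R<v_p(1-\theta)\qquad(R_1\le R\le R_2).
\end{equation}
Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,R_1]$ and to $0$ on $[R_2,\infty)$. Let $2\varrho_0=\min_\cK\varrho$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,\varrho_0]$ and to $1$ on $[2\varrho_0,\infty)$. Define
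\[
\Xi=\zeta(|y|)\,\chi(\varrho/\lambda).
\]
Then $\Xi=1$ on $\lambda\cK$, and $\Xi$ is supported in $\{|y|\le R_2,\ t\ge\varrho_0\lambda\}$. All the pointwise estimates below are on this set. There $ct\le\varrho\le t$, so the derivatives of $\Xi$ of order $k\le3$ are bounded by $Ct^{-k}$. We have
\[
\Xi^\sharp=\Xi_1\,\big(\partial_t+|y|^{-2}y\cdot\nabla\big)+\Xi_2\,\big(\partial_t+\delta^2y\cdot\nabla\big),
\]
where $\Xi_1=\chi\,\partial_t[\zeta(|y|)]\ge0$, $\Xi_2=\zeta\,\partial_t[\chi(\varrho/\lambda)]\ge0$ and $\Xi_1+\Xi_2=\partial_t\Xi$.

Lemma \ref{L1} applies to each of these two vectors paired with $Z/t=\partial_t+\theta y\cdot\nabla$. For the first, $\Xi_1$ is supported in $R_1\le|y|\le R_2$, and the hypothesis of the lemma is \eqref{R1}. For the second, \eqref{th1} gives
\[
0\le(\delta^2-\theta)|y|<v_p(1-\theta)\le v_p(1-\theta\delta^2|y|^2).
\]
By compactness,
\begin{equation}\label{cut}
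\cT(\Xi^\sharp,Z)(\xi)\ge c\,t\,\partial_t\Xi\,|\xi|^2,\qquad |Z\Xi|\le Ct\,\partial_t\Xi .
\end{equation}

\medskip\noindent\emph{Step 2: the multiplier.} Fix an integer $j\ge3q_1/(q_1-2)$ and set
\[
X=\Xi^j\phi_0Z,\qquad W=\phi_0\big(\Xi^j+t\,\partial_t(\Xi^j)\big).
\]
Then $ct^{-\nu}\Xi^j\le W\le Ct^{-\nu}$. From \eqref{leib}, \eqref{pos} and \eqref{cut},
\[
\cR[X](\xi)\ge2c_2W|\xi|^2+\sigma\phi_0\Xi^jQ(\xi),\qquad t^{-1}|X|+|\Div X|\le CW .
\]
Take $n=\sigma\phi_0\Xi^j+c_2W$ and $m=\frac{\Div X}{p+1}+n$. Then
\[
c_2W\le n\le CW,\qquad |m|\le CW,\qquad|\Box m|\le Ct^{-\nu-2}\,\Xi^{j-3}.
\]
The first two terms of \eqref{bulk} add up to at least $c_2W|\partial u|^2$. When $|u|$ is large, \eqref{kar} shows that the third term is at least $2c_2WH(u)$ and that the fourth is at most $c_2WH(u)$ in absolute value. Hence
\begin{equation}\label{low}
\cB[X]+m\big(uh(u)-Q(\partial u)\big)\ge c_2W e(u)-C'W .
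\end{equation}

\medskip\noindent\emph{Step 3: the error terms.} Let $r<r_0/2$ be small, independently of $u$ and $\lambda$, and let $t\le r$. Since $v^2=o(H(v))$ at infinity,
\begin{equation}\label{err1}
|G(Xu+mu)|\le CMW(1+|\partial u|)(t|\partial u|+|u|)\le\tfrac{c_2}4We(u)+C'W .
\end{equation}
Next put $v=u/A(t)$. By Young's inequality, the choice of $j$ and \eqref{pot}, we have for every $\eps\in(0,1)$
\[
\Xi^{j-3}v^2\le\eps\,\Xi^j|v|^{q_1}+C_\eps\le C\eps\,\Xi^j|H_t(v)|+C_\eps+1 .
\]
We multiply this by $t^{-\nu-2}A(t)^2$ and use $t^{-2}A(t)^2H_t(v)=H(u)$. For a suitable $\eps$ we get
\begin{equation}\label{err2}
\tfrac12u^2|\Box m|\le\tfrac{c_2}4We(u)+Ct^{-\nu-2}A(t)^2 .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} Apply \eqref{id} to $\eta X$ and $\eta m$, where $\eta=\eta(t)$ is smooth, equal to $1$ for $t\le r$ and to $0$ for $t\ge2r$. These are compactly supported in $\Omega$. The contribution of $\{r\le t\le2r\}$ and the integral of $C'W$ over $\{t\le r\}$ are bounded, uniformly in $\lambda$, by a quantity of the form
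\[
C_u=C'(r)\Big(1+\iint_{\{r\le t\le2r,\ |x|\le R_2t\}}e(u)\Big).
\]
Since $W\ge c\lambda^{-\nu}$ on $\lambda\cK$, the estimates \eqref{low}, \eqref{err1} and \eqref{err2} give, for small $\lambda$,
\begin{equation}\label{main}
\lambda^{-\nu}\iint_{\lambda\cK}e(u)\le C\int_{\varrho_0\lambda}^r\Psi(t)\frac{dt}t+C\,C_u,\qquad\Psi(t)=t^{N-1-\nu}A(t)^2 .
\end{equation}
By \eqref{logA}, $t\Psi'/\Psi\to\mu-\nu$ as $t\to0$. In case (ii) this limit is positive, so the right-hand side of \eqref{main} is bounded. In case (i) we may assume that $2(\mu-\nu)\le t\Psi'/\Psi\le\frac12(\mu-\nu)<0$ on $(0,r]$. The integral in \eqref{main} is then at most $C\Psi(\lambda)$, and $\Psi(\lambda)\to\infty$. It remains to choose $\lambda_0$ so small that $C_u\le\Psi(\lambda_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By \eqref{nc}, the function
\begin{equation}\label{rev}
u(x,t)=U(x_0+x,\,T(x_0)-t)
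\end{equation}
is admissible in $\{\delta_0|x|<t<r_0\}$ for some $r_0>0$. Apply Proposition \ref{P1} with $\delta=\delta_0$ and $\cK=\{|x|\le t,\ \frac12\le t\le1\}$. \qed

\section{Proof of Theorem \ref{T2}}

We first show that a bound on a space-time integral implies a bound at a fixed time, for every $p<p_S$. We then prove a small data lemma, which gives the lower bound, and conclude.

\subsection{From space-time bounds to bounds at a fixed time}

For $0<d<1$ and $i=1,2,3$, let $\Sigma_i=\{|x|\le1+id,\ |t-1|\le id\}$.

\begin{prop}\label{P2}
Let $F\in C^1(\R)$ satisfy $|F(v)|\le1+|v|^{q_2}$. In a neighbourhood of $\Sigma_3$, let $u$ satisfy {\rm(S1)} and \eqref{em}, with $F$ in place of $H$. Assume that
\[
\iint_{\Sigma_3}\big(u^2+|\partial u|^2+|F(u)|+G^2\big)\le M_0 .
\]
Then $\|u(1)\|_{L^2(B)}+\|\partial u(1)\|_{L^2(B)}\le C(N,q_2,d,M_0)$.
\end{prop}

\begin{proof}
Constants depend only on $N,q_2,d,M_0$. Fix $q_3\in(q_2,p_S+1)$ and put $\gamma=\frac2{q_3-2}$. Then $\gamma>\frac N2-1$ and $\gamma q_3=2+2\gamma$. For $x\in B_{1+d}$ and $0<r\le d$, let
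\[
P_r(x)=B(x,r)\times(1-r,1+r)\subset\Sigma_2 .
\]

\noindent\emph{Step 1: null hyperplanes.} Let $|\omega|=1$ and $L=\partial_t+\omega\cdot\nabla$. Let $\Phi=\Phi(t-\omega\cdot x)$ be smooth and nondecreasing, with $0\le\Phi\le1$. Then $\Phi^\sharp=\Phi'L$ and $L\Phi=0$, so $\cB[\Phi L]=\Phi'(Lu)^2$ by \eqref{leib}. Let $\vartheta\ge0$ be a cut-off supported in $\Sigma_3$ and equal to $1$ on $\Sigma_2$. The identity \eqref{id} with $X=\vartheta\Phi L$ and $m=0$ gives
\[
\iint\vartheta\,\Phi'(Lu)^2=-\iint\Phi\big((\vartheta^\sharp u)(Lu)+\cL\,L\vartheta+\vartheta\,G\,Lu\big)\le C .
\]
On a cylinder $P_r$, the argument of $\Phi$ ranges over an interval of length $4r$, and we can choose $\Phi'\ge\frac1{8r}$ on that interval. Summing over $\omega=\pm e_1,\dots,\pm e_N$, we obtain
\begin{equation}\label{morrey}
\iint_{P_r(x)}|\partial u|^2\le Cr .
\end{equation}

\noindent\emph{Step 2: averages.} Let $\bar u_r$ be the mean of $u$ over $P_r(x)$. By Poincar\'e's inequality and \eqref{morrey},
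\[
|\bar u_{r'}-\bar u_r|\le Cr^{1-N/2}\le Cr^{-\gamma}\qquad(r/2\le r'\le r).
\]
Since $|\bar u_d|\le C$, a dyadic sum gives $|\bar u_r|\le Cr^{-\gamma}$. The mean of $u(\cdot,1)$ over $B(x,r)$ differs from $\bar u_r$ by at most $Cr^{-N}\iint_{P_r(x)}|\partial_tu|\le Cr^{1-N/2}$. Therefore
\begin{equation}\label{avg}
\Big|\frac1{|B(x,r)|}\int_{B(x,r)}u(\cdot,1)\Big|\le Cr^{-\gamma}\qquad(x\in B_{1+d},\ 0<r\le d).
\end{equation}

\noindent\emph{Step 3: an improved Sobolev inequality.} Fix an integer $k\ge1+\gamma$, and let
\[
\psi(x)=\big((1+d)^2-|x|^2\big)_+^k,\qquad r_x=\tfrac d4(1+d-|x|).
\]
For $x\in B_{1+d}$, the function $\psi$ is comparable to $r_x^k$ on $B(x,r_x)$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $\psi|\nabla u(\cdot,1)|$. We apply the $L^1$ Poincar\'e inequality on the balls $B(x,2^{-i}r)$, sum over $i\ge0$ and use \eqref{avg}. For almost every $x\in B_{1+d}$ this gives
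\[
|u(x,1)|\le Cr\,\frac{\mathcal M(x)}{\psi(x)}+Cr^{-\gamma}\qquad(0<r\le r_x).
\]
Take $r=\min\big(r_x,(\psi(x)/\mathcal M(x))^{1/(1+\gamma)}\big)$. Then $|u(x,1)|\le Cr^{-\gamma}$, and so
\[
\psi^2|u(x,1)|^{q_3}\le C\psi^2r^{-2-2\gamma}\le C\big(1+\mathcal M(x)^2\big).
\]
By the maximal theorem in $L^2$,
\begin{equation}\label{sob}
\int\psi^2|u(1)|^{q_3}\,dx\le C+C\int\psi^2|\nabla u(1)|^2\,dx .
\end{equation}

\noindent\emph{Step 4: the local energy.} The function $E(t)=\int\psi^2\big(\frac12|\partial u|^2-F(u)\big)dx$ is continuous by (S1). By \eqref{em} with $i=0$,
\[
E'(t)=\int\big(\psi^2G-\nabla(\psi^2)\cdot\nabla u\big)\partial_tu\,dx .
\]
Thus $E$ and $E'$ are bounded in $L^1(1-d,1+d)$, and $|E(1)|\le C$. Since $q_2<q_3$, we get for every $\eps>0$
\[
\int\psi^2|\partial u(1)|^2\le C+2\int\psi^2|u(1)|^{q_2}\le C_\eps+\eps\int\psi^2|u(1)|^{q_3}.
\]
The left-hand side is finite. For $\eps$ small, this inequality and \eqref{sob} bound both $\int\psi^2|\partial u(1)|^2$ and $\int\psi^2|u(1)|^{q_3}$. As $\psi$ is bounded below on $B$, the proposition follows.
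\end{proof}

\subsection{Small data in a light cone}

\begin{lem}\label{L3}
There are $\eps_1=\eps_1(N,p)>0$ and $\lambda_1=\lambda_1(N,h,M)>0$ with the following property. Let $U$ be a solution, $\lambda\le\lambda_1$, $1<R_0\le2$, and
\[
v(x,t)=U(x_0+\lambda x,\,t_0+\lambda t)/A(\lambda).
\]
Suppose that $v$ is defined near $\overline{B_{R_0}}\times\{0\}$ and that $\|(v,\partial_tv)(0)\|_{H^1\times L^2(B_{R_0})}\le\eps_1$. Then $v$ is defined on $\{0\le t<R_0-|x|\}$, and $\|(v,\partial_tv)(t)\|_{H^1\times L^2(B_{R_0-t})}\le1$ for $0\le t<R_0$.
\end{lem}

\begin{proof}
The function $v$ satisfies \eqref{em} with the potential $H_\lambda$ and with $|G|\le M\lambda(1+|\partial v|)$. Let $t^*\in(0,R_0]$ be the largest number such that $v$ is defined on $\{0\le t<t^*,\ |x|<R_0-t\}$. For $1<R<R_0$ and $0\le\tau<\min(t^*,R)$, set $V_\tau(x)=v(x,\min(\tau,R-|x|))$ and
\[
Y(\tau)=\int_{B_{R-\tau}}\big(v^2+|\partial v|^2\big)(x,\tau)\,dx+\int_{B_R\setminus B_{R-\tau}}\Big(v^2+\Big|\nabla v-\frac x{|x|}\partial_tv\Big|^2\Big)(x,R-|x|)\,dx .
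\]
By Fubini's theorem, the following holds for almost every $R$. The function $Y$ is finite and continuous. For almost every $\tau$, we have $V_\tau\in H^1(B_R)$ with $\|V_\tau\|_{H^1(B_R)}^2\le Y(\tau)$, and \eqref{em} with $i=0$ can be integrated over the truncated cone. Together with $\partial_t(v^2)=2v\partial_tv$, it yields
\[
\tfrac12Y(\tau)-\int_{B_R}H_\lambda(V_\tau)=\tfrac12Y(0)-\int_{B_R}H_\lambda(V_0)+\int_0^\tau\!\!\int_{B_{R-t}}(G+v)\,\partial_tv .
\]
By \eqref{pot}, $|H_\lambda(z)|\le\frac14z^2+C|z|^{q_2}+o(1)$ as $\lambda\to0$, uniformly in $z$. We may assume $Y(0)\le\eps_1^2\le1$. The Sobolev inequality on $B_R$ then gives
\[
Y(\tau)\le C_0\Big(\eps_1^2+Y(\tau)^{q_2/2}+\int_0^\tau Y\Big)+o(1),\qquad C_0=C_0(N,p)\ge1.
\]
By continuity this holds for all $\tau$. Fix $Y_1\le1$ with $C_0Y_1^{q_2/2-1}\le\frac12$. As long as $Y\le Y_1$, Gronwall's lemma gives $Y\le2e^{4C_0}(C_0\eps_1^2+o(1))$. This is less than $Y_1/2$ if $\eps_1$ and $\lambda_1$ are small. Hence $Y\le Y_1$ throughout. Letting $R\to R_0$, we get the stated bound for $t<t^*$, and (S3) then forces $t^*=R_0$.
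\end{proof}

\subsection{Proof of Theorem \ref{T2} and Corollary \ref{C3}}

\paragraph{The upper bound.} Let $u$ be given by \eqref{rev}. We claim that there are $d$ and $C$, depending only on $N,p,\delta_0$, such that
\begin{equation}\label{claim}
\iint_{\lambda\Sigma_3}e(u)\le C\lambda^{N-1}A(\lambda)^2\qquad\text{for all small }\lambda .
\end{equation}
In cases (a) and (b) we have $\mu<\beta(\delta_0)$. We choose $d$ so that $\Sigma_3\subset\{\delta_0|x|<t\}$, and apply Proposition \ref{P1}(i).

In case (c), let $\ell=\nabla T(x_0)$, so that $|\ell|\le\delta_0$ by \eqref{nc}. Near the origin, $u$ is defined for $t+\ell\cdot x>o(|x|)$. Let $\Lambda:(x,t)\mapsto(x',t')$ be the Lorentz boost with
\[
t'=\frac{t+\ell\cdot x}{\sqrt{1-|\ell|^2}} .
\]
On the cone $\{v_p|x'|<t'\}$ we have $|x|+|t|\le Ct'$. Hence $u\circ\Lambda^{-1}$ is admissible in $\{v_p|x'|<t'<r_0\}$ for small $r_0$. Boosts preserve the set $\{|x|\le t,\ t>0\}$, which contains $\overline B\times\{1\}$ and is contained in $\{v_p|x|<t\}$. So for small $d$, all the sets $\Lambda\Sigma_3$ with $|\ell|\le\delta_0$ lie in one compact subset $\cK$ of $\{v_p|x'|<t'\}$. Since $\beta(v_p)=1>\mu$, Proposition \ref{P1}(i) applies to $u\circ\Lambda^{-1}$ with $\delta=v_p$. The boost preserves Lebesgue measure and changes $e(u)$ by a factor bounded in terms of $\delta_0$. This proves \eqref{claim}.

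Now let $u_\lambda(x,t)=u(\lambda x,\lambda t)/A(\lambda)$. It satisfies (S1) and \eqref{em} near $\Sigma_3$, with the potential $H_\lambda$ and a source $|G_\lambda|\le M\lambda(1+|\partial u_\lambda|)$. The estimate \eqref{claim} says that
\[
\iint_{\Sigma_3}\big(|\partial u_\lambda|^2+|H_\lambda(u_\lambda)|\big)\le C .
\]
For small $\lambda$ we have $M\lambda\le1$, and \eqref{pot} gives $|H_\lambda(v)|\le1+|v|^{q_2}$ and $v^2\le1+2(p+1)|H_\lambda(v)|$. So Proposition \ref{P2} applies with $F=H_\lambda$ and $M_0=M_0(N,p,\delta_0)$. We conclude that
\[
\cN(x_0,T(x_0),T(x_0)-\lambda)=\|u_\lambda(1)\|_{L^2(B)}+\|\partial u_\lambda(1)\|_{L^2(B)}\le K_2 .
\]

\paragraph{The lower bound.} Let $t_0=T(x_0)-\lambda$ with $\lambda$ small, and suppose that $\cN(x_0,T(x_0),t_0)<\eps_1$. By \eqref{nc}, the function $v$ of Lemma \ref{L3} is defined near $\overline B\times\{0\}$. The hypotheses of that lemma therefore hold for some $R_0>1$. Its conclusion shows that $(x_0,T(x_0))\in D_U$, a contradiction. This proves Theorem \ref{T2}.

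\paragraph{Similarity variables.} For \eqref{ex1} we have $A(\lambda)\sim\lambda^{-2/(p-1)}$. With $\lambda=e^{-s}$ and $w=w_{x_0}$,
\[
\nabla w=\lambda^{\frac{p+1}{p-1}}\nabla U,\qquad\partial_sw+y\cdot\nabla w+\tfrac2{p-1}w=\lambda^{\frac{p+1}{p-1}}\partial_tU .
\]
So for large $s$, the quantity $\|w\|_{H^1(B)}+\|\partial_sw\|_{L^2(B)}$ is comparable to $\cN$, with constants depending only on $p$. Corollary \ref{C3} follows from case (a). \qed

\section{Proof of Theorem \ref{T4}}

For every $x_0\in\R^N$, the function $u(x,t)=U(x_0+x,\bar T-t)$ is admissible in $\Omega=\{v_p|x|<t<\bar T\}$. By the definition of $\bar T$ and the Sobolev inequality, the integral of $e(u)$ over any fixed compact subset of $\Omega$ is bounded uniformly in $x_0$. Hence Proposition \ref{P1}(i), with $\delta=v_p$, gives \eqref{claim} for $\lambda\le\lambda_0$, where $\lambda_0$ is independent of $x_0$ and $C=C(N,p)$. As in Section 3.3, Proposition \ref{P2} yields
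\[
\sup_{x_0\in\R^N}\cN(x_0,\bar T,\bar T-\lambda)\le C(N,p)\qquad\text{for all small }\lambda .
\]
The bound in $L^2_{loc,u}$ follows by covering a unit ball with $C\lambda^{-N}$ balls of radius $\lambda$.

For the lower bound, suppose that this supremum is less than $\eps_0''$ for some small $\lambda$. Cover $B_2$ by finitely many unit balls. If $\eps_0''=\eps_0''(N,p)$ is small enough, Lemma \ref{L3} applies at every $x_0$, with $t_0=\bar T-\lambda$ and $R_0=2$. Then $(U,\partial_tU)$ is defined and bounded in $H^1_{loc,u}\times L^2_{loc,u}$ up to the time $t_0+\frac32\lambda>\bar T$. This contradicts the definition of $\bar T$. \qed

\appendix

\section{The balance laws for energy and momentum}

We recall the standard verification of (S2). Let $u$ be a distributional solution satisfying (S1), and denote mollification in $x$ by a subscript $\eps$. Then $u_\eps$ satisfies \eqref{em} with $G$ replaced by $G_\eps+h(u)_\eps-h(u_\eps)$. All terms pass to the limit provided that
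\begin{equation}\label{comm}
\big(h(u)_\eps-h(u_\eps)\big)\,\partial u_\eps\to0\quad\text{in the sense of distributions}.
\end{equation}
If $u$ is locally bounded, or if $N=2$, the first factor tends to $0$ in $L^2_{loc}$, and \eqref{comm} holds.

Let now $N\ge3$ and $h\in C^1$, with $|h'(v)|\le C(1+|v|^{4/(N-2)})$ as is usual in the Cauchy theory. Put $q=\frac{2(N+1)}{N-1}$. By a Strichartz solution (see \cite{GV}) we mean one that satisfies, locally,
\[
u\in L^{\frac{2(N+1)}{N-2}}_{t,x}\cap L^q_tB^{1/2}_{q,2},\qquad\partial u\in L^q_tB^{-1/2}_{q,2}.
\]
Then $|u|^{4/(N-2)}\in L^{(N+1)/2}_{loc}$, and $\frac1{q'}=\frac1q+\frac2{N+1}$. By H\"older's inequality and the characterization of Besov spaces by differences, $h(u)_\eps-h(u_\eps)$ is locally bounded in $L^{q'}_tB^{1/2}_{q',2}$. It tends to $0$ in distributions, hence weakly in that space. Since $\partial u_\eps$ converges strongly in the dual space, \eqref{comm} follows.

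\section{A limitation of the multiplier method}

The field $X=\zeta(|y|)^j\phi_0Z$ of Section 2 has the following properties.
\begin{enumerate}[(M1)]
\item It is $C^1$ on $\{t>0\}$, homogeneous of degree $1-\nu$, and zero for $\delta|x|\ge t$.
\item $\cR[X](\xi)\ge0$ whenever $Q(\xi)\ge0$, and at some point the inequality is strict for all such $\xi\ne0$.
\end{enumerate}
Our proof of the ODE rate needs $\nu>\mu$. The next statement shows that, when $\mu>0$, no such field exists for $\delta$ close to $1$. It does not say that the ODE rate fails.

\begin{prop}
If a field satisfies {\rm(M1)} and {\rm(M2)} with $0<\nu<1$, then $(1-\delta)^\nu\ge c(N,p)>0$.
\end{prop}

\begin{proof}
Put $k=1-\nu$ and $\eps=\frac{1-\delta}{1+\delta}$; we may assume $\eps\le\frac12$. Averaging over rotations preserves (M1) and (M2). In the coordinates $x_\pm=t\pm|x|$ we may therefore write
\[
X=x_+^k\big(X_-(z)\,\partial_{x_-}+X_+(z)\,\partial_{x_+}\big),\qquad z=x_-/x_+,
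\]
where $X_\pm(-\eps)=0$ and $X_-(1)=X_+(1)=:\kappa$. For $\xi=\xi_-dx_-+\xi_+dx_+$ we have $Q=-4\xi_-\xi_+$, and at $x_+=1$
\begin{align*}
\tfrac12\cR[X]={}&(kX_--zX_-')\,\xi_-^2+X_+'\,\xi_+^2\\
&+\Big((1-2c_p)(X_-'+kX_+-zX_+')-2c_p(N-1)\frac{X_+-X_-}{1-z}\Big)\xi_-\xi_+ .
\end{align*}
Taking $\xi_-=0$ shows that $X_+$ is nondecreasing and not constant, so $0\le X_+\le\kappa$ and $\kappa>0$. Taking $\xi_+=0$ shows that $z^{-k}X_-$ is nonincreasing on $(0,1]$, so $X_-(\eps)\ge\kappa\eps^k$. Finally, taking $\xi_-\xi_+=-1$ and $\xi_-^2=\frac{1-2c_p}{2\eps}$ gives
\[
X_-'\le C\big(\eps^{-1}|X_-|+\eps X_+'+\kappa\big)\qquad(|z|\le\eps).
\]
Gronwall's lemma, started at the last zero of $X_-$ in $[-\eps,\eps)$, yields $X_-(\eps)\le C\kappa\eps$. Hence $\eps^\nu\ge1/C$.
\end{proof}

\end{document}
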